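\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\newtheorem{lettercorollary}[lettertheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
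\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\avg}{avg}

\title[Cylinders of large entropy and spheres of large volume]{Self-shrinking cylinders of large entropy and minimal hyperspheres of large volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the topology of an embedded self-shrinker in $\R^4$ does not bound its entropy, and that the topology of an embedded minimal hypersurface of the round $\s^4$ does not bound its volume. There are properly embedded, asymptotically conical self-shrinkers diffeomorphic to the cylinder $\s^1\times\R^2$ with arbitrarily large entropy, and embedded minimal $3$-spheres in $\s^4$ with arbitrarily large volume and no continuous symmetry. Both statements fail in one dimension less. The examples are obtained by stacking many copies of a round sphere across a bi-rotational hypersurface and resolving the intersections with Scherk towers that wind in two alternating directions. The alternation cancels the topology. It also produces an attraction between neighboring towers, which holds the stack together.
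\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

A family of hypersurfaces of $\R^{n+1}$ moves by mean curvature flow if its normal velocity is the mean curvature vector $\mathbf H$. By Huisken's monotonicity formula \cite{Huisken}, the singularities of the flow are modeled on solutions of the form $\sqrt{-t}\,\Sigma$. The hypersurface $\Sigma$ then satisfies
\[
\mathbf H=-\tfrac12X^\perp
\]
and is called a self-shrinker. Self-shrinkers are the critical points of the Gaussian area
\[
F(\Sigma)=(4\pi)^{-n/2}\int_\Sigma e^{-|X|^2/4},
\]
that is, the minimal hypersurfaces of the metric $e^{-|X|^2/2n}|dX|^2$. For a self-shrinker of polynomial volume growth, $F(\Sigma)$ equals the entropy $\lambda(\Sigma)$ \cite[Lemma~7.10]{CM}, and it is the density of any singularity modeled on $\Sigma$ with multiplicity one. The cone over a minimal hypersurface of $\s^n$ is a self-shrinker with a singular vertex, and its entropy is proportional to the volume of its link.

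The group $O(2)\times O(2)$ acts on $\R^4=\CC^2$, whose points we write as
\[
X=(U,V)=(\rho\cos\psi\,e^{i\theta_1},\ \rho\sin\psi\,e^{i\theta_2}),\qquad \rho\ge0,\quad 0\le\psi\le\tfrac\pi2,
\]
and on the unit sphere $\s^4\subset\CC^2\times\R$. The invariant hypersurfaces are called bi-rotational. The following explicit ones occur in our statements:
\begin{itemize}
\item[(i)] the self-shrinking sphere $\s^3(r_0)=\{\rho=r_0\}$, with $r_0=\sqrt6$;
\item[(ii)] the Clifford cone $\mathcal C=\{\psi=\pi/4\}\subset\R^4$, whose entropy is $\pi/2$;
\item[(iii)] the equator $\s^3=\s^4\cap\CC^2$, of volume $2\pi^2$;
\item[(iv)] the Clifford hypersurface $\mathcal C'=\{|U|^2=1/3\}\subset\s^4$, a minimal $\s^1\times\s^2$ of volume $16\pi^2/(3\sqrt3)$.
\end{itemize}

A basic principle in the classification of self-shrinking and minimal \emph{surfaces} is that topology controls geometry. Brendle \cite{Brendle} proved that a properly embedded self-shrinker of genus zero in $\R^3$ is a plane, the round sphere or a round cylinder. Colding and Minicozzi \cite{CMcompact} proved that embedded self-shrinkers of bounded genus and entropy converge subsequentially, smoothly and with multiplicity one. In $\s^3$, a minimal sphere is an equator \cite{Almgren}, an embedded minimal surface of genus $\gamma$ has area at most $8\pi(\gamma+1)$ \cite{ChoiWang,YangYau}, and those of a given genus form a compact set \cite{ChoiSchoen}.

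In the next dimension, uniqueness is known to fail. Hsiang \cite{Hsiang} found infinitely many bi-rotational embedded minimal spheres in $\s^4$ (see also \cite{CS}), and Wang, Wang and Zhou \cite{WWZ} produced a circle-invariant one by min-max. Angenent, Ilmanen and Vel\'azquez found infinitely many bi-rotational embedded self-shrinkers diffeomorphic to $\s^1\times\R^2$ (see \cite{Ilmanen}). These two sequences converge with multiplicity one, to the suspension of the Clifford torus and to $\mathcal C$, so that their volumes and entropies are bounded. The recent constructions of Kapouleas and Zou \cite{KZ}, in both ambient spaces, and of T.~Wang \cite{TWang} give sequences whose topology varies. Silva Neto \cite{SN} described the global behavior of all bi-rotational self-shrinkers, including the role of the round sphere as a separatrix. These works leave open whether topology still bounds the entropy, or the volume, of an embedded example.

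\subsection{The results}

We show that it does not, even for the topological types of the round cylinder and of the equator.

\begin{lettertheorem}[Cylinders of large entropy]\label{thmA}
For every integer $N\ge1$ there is a sequence of smooth, properly embedded, asymptotically conical self-shrinkers $\Sigma_i\subset\R^4$, each diffeomorphic to $\s^1\times\R^2$, such that
\[
\Sigma_i\longrightarrow N\,\s^3(r_0)+\mathcal C\quad\text{as varifolds},\qquad
\lambda(\Sigma_i)\longrightarrow N\lambda(\s^3)+\frac\pi2 .
\]
In particular, the entropies of embedded self-shrinkers diffeomorphic to $\s^1\times\R^2$ are unbounded.
\end{lettertheorem}

By a theorem of Lee and Zhao \cite{LZ}, each $\Sigma_i$ models a singularity of the flow of a closed embedded hypersurface. For $N\ge2$, Theorem~\ref{thmA} also shows that the multiplicity one conclusion of \cite{CMcompact} has no analogue in $\R^4$: with fixed topology and bounded entropy, any multiplicity can occur in the limit.

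\begin{lettertheorem}[Minimal hyperspheres of large volume]\label{thmB}
For every integer $N\ge1$ there is a sequence of closed embedded minimal hypersurfaces $\Sigma_i\subset\s^4$, diffeomorphic to $\s^3$ if $N$ is odd and to $\s^1\times\s^2$ if $N$ is even, such that
\[
\Sigma_i\longrightarrow N\,\s^3+\mathcal C'\quad\text{as varifolds},\qquad
|\Sigma_i|\longrightarrow 2\pi^2N+\frac{16\pi^2}{3\sqrt3}.
\]
In particular, the round $\s^4$ contains embedded minimal $3$-spheres of arbitrarily large volume.
\end{lettertheorem}

When $N\ge2$, the hypersurfaces of both theorems are preserved by only finitely many orthogonal transformations. As far as we know, all minimal hyperspheres of $\s^4$ in the literature have a continuous group of symmetries. Taking products and cones gives the following.

\begin{lettercorollary}[Higher dimensions and cones]\label{thmC}
\leavevmode
\begin{enumerate}
\item[(i)] Let $n\ge2$. The properly embedded self-shrinkers of $\R^{n+1}$ diffeomorphic to $\s^1\times\R^{n-1}$ have bounded entropy if and only if $n=2$.
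\item[(ii)] There are minimal hypercones in $\R^5$, smooth and embedded away from the vertex and homeomorphic to $\R^4$, of arbitrarily large density.
\end{enumerate}
\end{lettercorollary}

Both theorems come from one gluing result. It applies to an \emph{admissible pair} (Definition~\ref{def:pair}): two bi-rotational minimal hypersurfaces, a base $\cB$ and a spine $\cS$, that meet almost orthogonally along one torus and satisfy conditions on their invariant Jacobi fields.

\begin{lettertheorem}[Stacking along a spine]\label{thmD}
Let $(\cB,\cS)$ be an admissible pair in Gaussian $\R^4$ or in $\s^4$. For every $N\ge1$, the varifold $N\cB+\cS$ is a limit of properly embedded minimal hypersurfaces whose diffeomorphism type depends only on $\cS$ and on the parity of $N$.
\end{lettertheorem}

\begin{remark}[Scope of Theorem~\ref{thmA}]
Our self-shrinkers are noncompact. We do not decide whether $\R^4$ contains an embedded self-shrinking $3$-sphere other than the round one, nor whether topology bounds the entropy of \emph{closed} embedded self-shrinkers in $\R^4$. Theorem~\ref{thmD} would settle both questions if $\s^3(r_0)$ had a compact admissible spine, but we know of none.
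\end{remark}

\subsection{The method}\label{sec:method}

Take $N$ nearly parallel copies of $\cB$. Each meets $\cS$ in a torus with coordinates $(\theta_1,\theta_2)$. We replace a neighborhood of this torus by the product of a circle with a small singly periodic Scherk surface, or tower. The periodic variable of the tower can be any integer combination of $\theta_1$ and $\theta_2$ with large gradient, and we use alternately
\[
\chi_1=k\theta_1-\theta_2\qquad\text{and}\qquad\chi_2=k'\theta_2-\theta_1 .
\]
This choice has three effects.

First, the topology cancels. Each copy of $\cB$ consists of two solid tori. Because of the coefficient $-1$, attaching them through a tower to a solid torus produces a solid torus again, with its meridian turned from one coordinate direction to the other (Proposition~\ref{prop:topology}).

Second, the stack can be balanced. Since $\cB$ is unstable, each copy is pushed away from $\cB$ by a force proportional to its displacement. Two consecutive towers at distance $L$, in units of their size, oscillate in orthogonal directions, so their tails do not interact in the linear approximation. We choose $k'$ so that their periods nearly agree. The cubic term of the minimal surface equation is then resonant, and it produces an attraction of order $Le^{-2L}$ (Proposition~\ref{prop:attraction}).

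Third, the construction is invariant under the finite group $\{\chi_1=\chi_2=0\}$, which is almost dense in the torus. In the quotient, the circle factor of every tower is short, and the many unstable modes of a long tower do not appear (Lemma~\ref{lem:scherk}).

Desingularization by Scherk towers is due to Kapouleas \cite{Kapouleas} and Traizet \cite{Traizet}. It was applied to self-shrinkers in \cite{KKM,Nguyen}, and to surfaces in circle-fibered $4$-manifolds in \cite{FT}. The interaction of parallel towers in $\R^3$ was studied by Chen and Traizet \cite{ChenTraizet}. Stacks joined by catenoidal necks, whose topology grows, were built by Wiygul \cite{Wiygul}, and the stability of the two halves of $\s^3$ also underlies the doublings of \cite{KZ}. The new ingredient here is the chain of crossed towers.

\subsection{Organization}

Section~\ref{sec:invariant} treats bi-rotational hypersurfaces and conical ends, and Section~\ref{sec:pairs} exhibits the admissible pairs. Section~\ref{sec:chain} builds approximate solutions and determines their topology. Section~\ref{sec:solve} solves the equation up to $2N$ obstructions, and Section~\ref{sec:forces} removes them. The statements above are proved in Section~\ref{sec:proofs}, as follows.

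\begin{itemize}
\item[]\textbf{Theorem~\ref{thmD}} is contained in Theorem~\ref{thm:gluing}.
\item[]\textbf{Theorem~\ref{thmA}} follows from it and Proposition~\ref{prop:gaussian}.
\item[]\textbf{Theorem~\ref{thmB}} follows from it and Proposition~\ref{prop:clifford}.
\end{itemize}

\section{Bi-rotational hypersurfaces}\label{sec:invariant}

From now on $(W,g)$ is either the Gaussian space $(\CC^2,e^{-\rho^2/6}|dX|^2)$ or the unit sphere $\s^4\subset\CC^2\times\R$. In this section we describe the bi-rotational pieces used in the construction.

\subsection{The orbit space}

Let $\TT=(\R/2\pi\Z)^2$. The set $\{UV\ne0\}\subset W$ is a product $\QQ\times\TT$, where $\QQ$ is the interior of the orbit space, and
\[
g=g_\QQ+h_1^2\,d\theta_1^2+h_2^2\,d\theta_2^2
\]
for positive functions $h_1,h_2$ on $\QQ$. A bi-rotational hypersurface is minimal if and only if its profile curve is a geodesic of
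\[
\hat g=\Phi^2g_\QQ,\qquad \Phi=\text{const}\cdot h_1h_2
\]
(see \cite{HL}). We call $\{V=0\}$ and $\{U=0\}$ the axes. We use the standard theory of the singular initial value problem there. From each point of an axis, other than the fixed points of the group, issues exactly one geodesic that generates a smooth hypersurface. This hypersurface depends smoothly on the initial point and on any parameters in the metric. Its bounded invariant Jacobi fields are the multiples of the variation field obtained by moving the initial point, and the other invariant Jacobi fields have a logarithmic singularity.

\subsection{Conical ends}\label{sec:ends}

In $\R^4$, consider graphs $\psi=\frac\pi4+v(\rho,\theta)$ over the Clifford cone. The Euclidean mean curvature flow of such graphs has the form $\partial_tv=\mathcal M(v)$. Here $\rho^2\mathcal M$ is a quasilinear elliptic operator in the derivatives $\rho\partial_\rho,\partial_{\theta_1},\partial_{\theta_2}$, whose coefficients are smooth functions of $v$ and of these first derivatives of $v$. The graph is a self-shrinker if and only if
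\[
\mathcal E(v):=\mathcal M(v)-\tfrac12\rho\,\partial_\rho v=0 .
\]
For a function $v$ on $\{\rho\ge R\}$, put $\tilde v(r,\theta,t)=v(r/\sqrt{-t},\theta)$ on $\Omega=[1,4]\times\TT\times[-R^{-2},0)$. Then
\begin{equation}\label{eq:parabolic}
\mathcal M(\tilde v)-\partial_t\tilde v=r^{-2}\,\big(\rho^2\mathcal E(v)\big)^{\sim}.
\end{equation}
Fix $\alpha\in(0,1)$. Let $\|v\|_{\cX_\infty}$ be the parabolic $C^{2,\alpha}(\Omega)$ norm of $\tilde v$, and let $\|f\|_{\cY_\infty}$ be the parabolic $C^{0,\alpha}(\Omega)$ norm of $(\rho^2f)^\sim$. Related spaces are used in \cite{KKM,ChSch}. By \eqref{eq:parabolic}, $\mathcal E$ is a smooth map from a neighborhood of $0$ in $\cX_\infty$ to $\cY_\infty$.

\begin{lemma}[Linear theory on an end]\label{lem:end}
If $R$ is large and $v_0$ is small in $\cX_\infty$, then $L=D\mathcal E(v_0)$ has the following properties, for bounded functions $v\in C^{2,\alpha}_{\rm loc}(\{\rho\ge R\})$:
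\begin{enumerate}
\item[(i)] $\sup|v|\le2\sup_{\rho=R}|v|+2\sup\rho^2|Lv|$, and $v>0$ if $Lv=0$ and $v>0$ on $\{\rho=R\}$;
\item[(ii)] $\|v\|_{\cX_\infty}\le C\big(\|Lv\|_{\cY_\infty}+\sup|v|+\|v\|_{C^{2,\alpha}(R\le\rho\le10R)}\big)$;
\item[(iii)] $v\mapsto(Lv,v|_{\rho=R})$ is an isomorphism from $\cX_\infty$ onto $\cY_\infty\times C^{2,\alpha}(\TT)$.
\end{enumerate}
Moreover, let $M$ be a manifold without boundary that coincides with $\{\rho\ge R\}$ outside a compact set. Any second-order elliptic extension of $L$ to $M$ is Fredholm of index zero between the corresponding H\"older spaces.
\end{lemma}

\begin{proof}
We have $L=\rho^{-2}L'-\frac12\rho\partial_\rho$, where the coefficients of $L'$ with respect to $\rho\partial_\rho$ and $\partial_{\theta_i}$ are bounded independently of $R$. Hence, for large $R$,
\[
L(2-R/\rho)\le-\rho^{-2}\qquad\text{and}\qquad L\rho<0 .
\]
As there is a positive supersolution, the maximum principle holds on compact domains. We compare $\pm v$ with a multiple of $2-R/\rho$ plus $\delta\rho$, and let $\delta\to0$. Together with the strong maximum principle, this gives (i).

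By \eqref{eq:parabolic} and the interior parabolic Schauder estimate, the norm of $\tilde v$ on $[2,3]\times\TT\times[-\frac12R^{-2},0)$ is bounded by the right-hand side of (ii). Since $\tilde v$ is invariant under parabolic dilations, this controls it on the part of $\Omega$ where $\rho\ge5R$. The last term of (ii) controls the rest. For (iii), solve the Dirichlet problem on $\{R\le\rho\le R'\}$, let $R'\to\infty$, and use (i) and (ii).

Finally, extend $2-R/\rho$ to a positive function on $M$. It is a strict supersolution of $L-q$ for a suitable compactly supported $q\ge0$. The same arguments show that $L-q$ is invertible, and multiplication by $q$ is a compact operator.
\end{proof}

By (iii) and the implicit function theorem, the small bi-rotational solutions of $\mathcal E(v)=0$ form a smooth curve in $\cX_\infty$, parametrized by $v(R)$. We call them \emph{trumpets}. They are among the ends studied in \cite{ChangSpruck,Park,SN}. By (i), the invariant Jacobi fields of a trumpet that are bounded, as variations of $v$, are the multiples of the variation field of this family. On a trumpet, boundedness always has this meaning.

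\subsection{Legs and admissible pairs}

\begin{definition}[Legs]\label{def:leg}
A \emph{leg} at $o\in\QQ$ is an embedded bi-rotational minimal hypersurface whose profile curve starts at $o$ and either ends on an axis or ends in a trumpet. In the first case the leg is a solid torus. A solid torus whose boundary is parametrized by $(\theta_1,\theta_2)$ has \emph{type} $i$ if its meridians are the circles $\theta_i=\text{const}$. Thus a leg has type $1$ if it ends on $\{V=0\}$, and type $2$ if it ends on $\{U=0\}$.
\end{definition}

Up to a factor, a leg has exactly one bounded invariant Jacobi field $J$. We regard $J$ as a scalar Jacobi field of $\hat g$ along the profile curve. The leg is \emph{regular} if $J(o)\ne0$, and we then set
\[
\kappa:=J'(o)/J(o),
\]
where the derivative is taken with respect to $\hat g$-arclength, into the leg.

For a regular leg, the profile curves of the family that generates $J$ foliate a neighborhood of $o$. So every point $z$ near $o$ is the starting point of a nearby leg, which depends smoothly on $z$. Let $T(z)$ be its initial unit tangent, and let $n$ be a unit normal to $T=T(o)$. At $o$ we have $\nabla_TT=0$ and $\nabla_nT=\kappa n$. Therefore, in normal coordinates of $\hat g$ centered at $o$,
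\begin{equation}\label{eq:tangent}
T(z)=T+\kappa\lan z,n\ran n+O(|z|^2).
\end{equation}

\begin{definition}[Admissible pairs]\label{def:pair}
Let $\cB$ and $\cS$ be properly embedded bi-rotational minimal hypersurfaces that meet only in the torus over a point $o\in\QQ$. Suppose that this torus divides each of them into two regular legs, and let $\kappa_\cB$ and $\kappa_\cS$ be the sums of the numbers $\kappa$ over the two legs of $\cB$ and of $\cS$. The pair $(\cB,\cS)$ is \emph{admissible} if:
\begin{enumerate}
\item[(a)] the legs of $\cB$ have types $1$ and $2$, their Jacobi fields have no zeros, and $\kappa_\cB>0$;
\item[(b)] one leg of $\cS$, called the first, has type $1$, and $\kappa_\cS\ne0$;
\item[(c)] the angle $\vartheta$ of intersection satisfies $|\cos\vartheta|\le\delta_0$, where $\delta_0$ is the absolute constant of Lemma~\ref{lem:scherk}.
\end{enumerate}
\end{definition}

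The signs of $\kappa_\cB$ and $\kappa_\cS$ do not change if the Jacobi fields are multiplied by a positive function that is smooth across $o$, or if the curve is reparametrized. The condition $\kappa_\cS\ne0$ says that the Jacobi fields of the two legs of $\cS$ have linearly independent Cauchy data at $o$.

\section{The two admissible pairs}\label{sec:pairs}

In both ambient spaces the base is a round $3$-sphere. In $\s^4$ the spine is explicit, and in Gaussian space it is a self-shrinker close to the Clifford cone.

\subsection{The base}

\begin{lemma}[The round spheres]\label{lem:base}
Condition \textup{(a)} holds for $\cB=\s^3(r_0)\subset\R^4$ if $\psi(o)$ is close to $\pi/4$, and for the equator $\cB=\s^3\subset\s^4$ if $\sin^2\psi(o)=2/3$.
\end{lemma}

\begin{proof}
Up to a constant factor, the Jacobi operator is $\Delta+\Lambda$ on the unit sphere $\s^3$, with $\Lambda=6$ in the first case and $\Lambda=3$ in the second. In the variable $x=\sin^2\psi$, the invariant Jacobi equation is $4(x(1-x)J')'+\Lambda J=0$. Its solution regular at $x=0$ is $J=\sum c_jx^j$, where
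\[
c_0=1,\qquad c_{j+1}=\frac{j(j+1)-\Lambda/4}{(j+1)^2}\,c_j .
\]
Thus $c_1<0$, and $c_2\le c_j<0$ for $j\ge2$. Hence $J'<0$ and $J\ge1+c_1x+c_2x^2/(1-x)$. For $\Lambda=6$ we have $(c_1,c_2)=(-\frac32,-\frac3{16})$, so $J(\frac12)\ge\frac5{32}$. For $\Lambda=3$ we have $(c_1,c_2)=(-\frac34,-\frac{15}{64})$, so $J(\frac23)\ge\frac3{16}$. The Jacobi field of the other leg is $J(1-x)$. On each leg the field is therefore positive and increases away from $o$.
\end{proof}

\subsection{The spine in the sphere}

\begin{proposition}[The equator and the Clifford hypersurface]\label{prop:clifford}
The pair $(\s^3,\mathcal C')$ is admissible, and both legs of $\mathcal C'$ have type $1$.
\end{proposition}

\begin{proof}
The hypersurface $\mathcal C'=\s^1(\sqrt{1/3})\times\s^2(\sqrt{2/3})$ meets the equator orthogonally in the torus $\sin^2\psi=2/3$. This gives (a) and (c). Its legs are the products of the circle with the two hemispheres, and they have type $1$. Its Jacobi operator is $\Delta+6$, which acts on invariant functions as a multiple of $\Delta+4$ on the unit sphere $\s^2$. Since $4$ is not an eigenvalue of $\s^2$, reflection shows that a nonzero solution on a hemisphere has neither zero Dirichlet data nor zero Neumann data. So both legs are regular, and by symmetry $\kappa_\cS\ne0$.
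\end{proof}

\subsection{The spine in Gaussian space}

The spines are the self-shrinkers of Angenent, Ilmanen and Vel\'azquez described in \cite{Ilmanen}. We give a construction, because we need to control their Jacobi fields.

A dot denotes $\rho\,d/d\rho$. The graph $\psi=\frac\pi4+v(\rho)$ is a self-shrinker if and only if
\begin{equation}\label{eq:ode}
\frac{\ddot v}{1+\dot v^2}+\Big(3-\frac{\rho^2}2\Big)\dot v+2\tan2v=0 .
\end{equation}
The linearization at the cone is
\[
\mathcal Pv:=\ddot v+(3-\tfrac12\rho^2)\dot v+4v=0 .
\]
With $\omega=\frac12(3+i\sqrt7)$, it has the complex solution
\begin{equation}\label{eq:series}
\Theta=\rho^{-\omega}\sum_{j\ge0}q_j\Big(\frac{\rho^2}6\Big)^j,\qquad q_0=1,\quad q_j=\frac{3(2j-2-\omega)}{2j(2j-i\sqrt7)}\,q_{j-1},
\end{equation}
whose real and imaginary parts are linearly independent. Put $m=m_1+im_2:=-\dot\Theta(r_0)/\Theta(r_0)$. We identify Cauchy data at $\rho=r_0$ with complex numbers $\zeta$ by
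\[
(v,\dot v)(r_0)=\big(\re\zeta,\ -\re(m\zeta)\big).
\]

\begin{lemma}[The spiral]\label{lem:spiral}
For small $a>0$, the profile curve leaving the axis $\{V=0\}$ at $\rho=a$ is the graph of a solution $v_a$ of \eqref{eq:ode} on $(a,r_0]$. There is a constant $K$ such that $|v_a|+|\dot v_a|\le K(a/\rho)^{3/2}$ for $Ka\le\rho\le r_0$. The Cauchy data $\zeta(a)$ of $v_a$ are nonzero, and
\[
a\,\zeta'(a)/\zeta(a)\longrightarrow\omega\qquad\text{as }a\to0 .
\]
\end{lemma}

\begin{proof}
On a self-shrinker $\Delta\rho^2=6-|X^\perp|^2$, so $\rho$ increases as the curve leaves the axis. The function $E=\cos2v/\sqrt{1+\dot v^2}$, which is the Lyapunov function of \cite[Section~6]{SN}, satisfies
\[
\dot E=(3-\tfrac12\rho^2)\,\dot v^2E .
\]
Hence $E$ is positive and nondecreasing, and the curve remains a graph up to $\rho=r_0$.

Let $\tau=\log(\rho/a)$. In this variable the coefficient $\rho^2$ of \eqref{eq:ode} equals $a^2e^{2\tau}$, and at any fixed $\tau>0$ the solution depends smoothly on $a^2$, up to $a=0$. For $a=0$, the identity for $\dot E$ and LaSalle's principle give $(v,\dot v)\to0$ as $\tau\to\infty$. By uniqueness, $(v,\dot v)$ is never zero.

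Define $A(\tau)\in\CC$ by $(v,\dot v)=\re\big(a^\omega A\,(\Theta,\dot\Theta)\big)$. The map $\zeta\mapsto\re(\zeta\rho^\omega(\Theta,\dot\Theta))$ is an isomorphism from $\CC$ to $\R^2$ that depends smoothly on $\rho^2\in[0,6]$. So \eqref{eq:ode} becomes
\[
\frac{dA}{d\tau}=e^{\omega\tau}\,\mathcal R\big(a^2e^{2\tau},\,e^{-\omega\tau}A\big),
\]
where $\mathcal R$ is smooth and vanishes to third order in its second argument. In particular, $|dA/d\tau|\le Ce^{-3\tau}|A|^3$. Fix $\tau_0$ such that $e^{-3\tau_0}|A(\tau_0)|^2$ is small when $a=0$. For small $a$, the modulus $|A|$ then stays between two positive constants from $\tau_0$ until $\rho=r_0$. This gives the bound on $v_a$.

In this range, the derivative of the right-hand side with respect to $A$ is $O(e^{-3\tau})$, and its derivative $a\partial_a$ at fixed $\tau$ is $O(a^2e^{-\tau})$. By Gronwall's inequality, $a\partial_aA=O(a^2)$. Since $\zeta(a)=a^\omega\Theta(r_0)A(\log(r_0/a))$, we get $a\zeta'/\zeta=\omega+O(a^2)$.
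\end{proof}

Small trumpets extend as graphs to $\rho\ge2$. Their Cauchy data at $r_0$ form a smooth curve $\mathcal K\subset\CC$ through $0$. Its tangent $\zeta_*$ at $0$ represents the bounded solution $v_*$ of $\mathcal Pv_*=0$ with $v_*(R)=1$.

\begin{lemma}[Two nonvanishing values]\label{lem:values}
We have $\re\zeta_*>0$ and $\re(\omega\zeta_*)>0$.
\end{lemma}

\begin{proof}
\emph{Step 1: the outer solution.} For $\rho\ge r_0$, the function $f=1-4\rho^{-2}+\frac{12}5\rho^{-4}$ is positive and satisfies $\mathcal Pf=-\frac{16}5\rho^{-4}(\rho^2-6)\le0$. By Lemma~\ref{lem:end}(i), $v_*>0$ near infinity. As long as $v_*>0$ and $\rho\ge r_0$, the Wronskian $\rho^3e^{-\rho^2/4}(\dot v_*f-v_*\dot f)$ is nondecreasing, and it tends to $0$ at infinity. So $v_*/f$ is nonincreasing there. It follows that $v_*>0$ on $[r_0,\infty)$, which is the first claim, and that
\begin{equation}\label{eq:outer}
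\frac{\dot v_*}{v_*}(r_0)\le\frac{\dot f}f(r_0)=\frac83 .
\end{equation}

\emph{Step 2: the number $m$.} By \eqref{eq:series}, $m=\omega-\sum2jq_j/\sum q_j$. To four decimal places,
\[
\begin{aligned}
q_1&=0.0682-0.9020\,i,&\qquad q_2&=-0.1045-0.1706\,i,\\
q_3&=-0.0251-0.0351\,i,& q_4&=-0.0050-0.0075\,i,
\end{aligned}
\]
and $|q_j|\le\frac3{2j}|q_{j-1}|$ for $j\ge5$. Hence $\sum q_j=0.934-1.115\,i$ with an error less than $0.005$, and $\sum2jq_j=-0.472-2.757\,i$ with an error less than $0.045$. Therefore $m=0.255+2.789\,i$ with an error less than $0.04$. In particular $m_1<0.3$ and $m_2>2.7$, so that $3m_2/\sqrt7-m_1>2.75$.

\emph{Step 3: conclusion.} Writing $\omega$ as a real combination of $1$ and $m$, we find
\[
\re(\omega\zeta_*)=\frac{\sqrt7}{2m_2}\Big(\frac{3m_2}{\sqrt7}-m_1-\frac{\dot v_*}{v_*}(r_0)\Big)v_*(r_0),
\]
which is positive by \eqref{eq:outer} and Step~2.
\end{proof}

\begin{proposition}[Spines near the Clifford cone]\label{prop:gaussian}
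There are self-shrinkers $\cS_i\subset\R^4$ such that $(\s^3(r_0),\cS_i)$ is admissible and the second leg of $\cS_i$ ends in a trumpet. They converge to $\mathcal C$ as varifolds, and $F(\cS_i)\to\pi/2$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:spiral}, $\zeta(a)$ tends to $0$ as $a\to0$ and winds around $0$ infinitely often. So $\zeta(a_i)\in\mathcal K$ for some sequence $a_i\to0$, and $v_{a_i}$ continues as a trumpet. Let $\cS_i$ be the resulting hypersurface. Its profile curve is a graph over $\rho$, so it is embedded and meets $\{\rho=r_0\}$ in a single torus. There $\psi\to\pi/4$ and $\vartheta\to\pi/2$, which gives (a) and (c) for large $i$.

The Cauchy data of the Jacobi field of the outer leg span the tangent line of $\mathcal K$ at $\zeta(a_i)$, which converges to $\R\zeta_*$. Those of the inner leg span $\R\zeta'(a_i)$, which converges to $\R\omega\zeta_*$. By Lemma~\ref{lem:values}, both legs are regular for large $i$, and $\kappa_\cS\ne0$ because $\omega$ is not real. The convergence follows from the bound in Lemma~\ref{lem:spiral}, since the trumpets tend to $0$ in $\cX_\infty$ and the part of $\cS_i$ in $\{\rho\le Ka_i\}$ has volume $O(a_i^3)$.
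\end{proof}

\section{Chains of crossed towers}\label{sec:chain}

We now fix an admissible pair $(\cB,\cS)$ and an integer $N\ge1$, and build approximate solutions. We normalize $\Phi(o)=1$ and take normal coordinates $z\in\R^2$ of $\hat g$ at $o$. We arrange that the first and second legs of $\cS$ leave $o$ in the directions $-\be_1$ and $\be_1$. The legs of $\cB$ then leave $o$ in directions $\pm\bt$, and we let $\bn$ be the unit normal to $\bt$ with $n_1:=\lan\bn,\be_1\ran>0$. For $T\in\{\pm\be_1,\pm\bt\}$, let $\kappa_T$ be the number $\kappa$ of the corresponding leg, and set $n_{\pm\be_1}=\be_2$ and $n_{\pm\bt}=\bn$. Fix a small $\delta>0$ such that each of the four profile curves meets $\{|z|\le3\delta\}$ only in a radius.

\subsection{The tower}

Let $(x,y)$ be orthonormal coordinates along the bisectors of $\be_1$ and $\bt$. Scherk's singly periodic minimal surface, modulo its period, is
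\[
\cT=\Big\{\cos^2\tfrac\vartheta2\,\cosh\frac x{\cos\frac\vartheta2}-\sin^2\tfrac\vartheta2\,\cosh\frac y{\sin\frac\vartheta2}=\cos\chi\Big\}\subset\R^2\times\R/2\pi\Z .
\]
It is an embedded sphere with four punctures \cite{Karcher,Kapouleas}. It consists of a compact \emph{core} and four \emph{wings}
\[
\big\{\big(b_T+sT+u_T(s,\chi)\,n_T,\ \chi\big):\ s\ge R_0\big\},\qquad T\in\{\pm\be_1,\pm\bt\},
\]
where $b_T\in\R^2$ is a multiple of $n_T$ and $R_0$ is a large constant. Solving the defining equation for large $s$ gives
\begin{equation}\label{eq:tail}
u_T=\pm a_0e^{-s}\cos\chi+O(e^{-2s}),
\end{equation}
with the same estimate for all derivatives. Here $a_0>0$ is the same for the four wings, which are congruent. We write $\nu=(\nu_1,\nu_2,\nu_3)$ for the unit normal, where $\nu_3$ is the component along $\partial_\chi$.

\begin{lemma}[Jacobi fields of the tower]\label{lem:scherk}
There is $\delta_0>0$ such that, if $|\cos\vartheta|\le\delta_0$, then every bounded Jacobi field on the flat product $\cT\times\R/2\pi\Z\subset\R^2\times\TT$ is a linear combination of $\nu_1,\nu_2,\nu_3$.
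\end{lemma}

\begin{proof}
The Gauss map identifies $\cT$ conformally with $\s^2$ minus four points, and the Jacobi operator of $\cT$ is $\mathcal J=\Delta+|A|^2=\frac12|A|^2(\Delta_{\s^2}+2)$. The Fourier coefficients of a bounded Jacobi field on the product are bounded solutions of $\mathcal Jf_j=j^2f_j$ on $\cT$. As in \cite{MR}, $f_0$ extends across the punctures to a first spherical harmonic, that is, to a combination of the $\nu_a$.

In a stereographic coordinate $w$, the Weierstrass representation of $\cT$ gives
\[
|A|^2=\frac{2\,|w^4-2w^2\cos\vartheta+1|^2}{\sin^2\vartheta\,(1+|w|^2)^4},\qquad y:=\nu_3^2=\Big(\frac{1-|w|^2}{1+|w|^2}\Big)^2 .
\]
For $\vartheta=\pi/2$ this implies $|A|^2\le\frac12(1+y)^2$. Since $\Delta_{\s^2}y=2-6y$, the function $f=2+y$ satisfies
\[
\mathcal Jf=(3-2y)|A|^2\le f-\tfrac12(1-y)^2-y^3<f .
\]
By compactness of $\s^2$, the inequality $\mathcal Jf<f$ persists for $|\cos\vartheta|\le\delta_0$.

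Let $j\ge1$. Then $f_j$ tends to $0$ along the wings, because any limit of its translates is a bounded solution of $\Delta h=j^2h$ on a flat cylinder. If $\pm f_j/f$ had a positive maximum $c$, then at that point $j^2cf=\pm\mathcal Jf_j\le c\mathcal Jf<cf$, which is absurd. So $f_j=0$.
\end{proof}

\subsection{The rescaled metric}

For a large integer $k$, set
\[
\eps=\frac{h_1(o)}k,\qquad k'=\Big\lfloor\frac{h_2(o)}\eps\Big\rfloor,\qquad \ell=\tfrac12\log\frac1\eps ,
\]
and let $\chi_1=k\theta_1-\theta_2$ and $\chi_2=k'\theta_2-\theta_1$. The group $\Gamma=\{\theta\in\TT:\chi_1=\chi_2=0\}$ has order $kk'-1$ and is $O(\eps)$-dense in $\TT$. \emph{All hypersurfaces and functions below are invariant under $\Gamma$ and under the conjugation $\theta\mapsto-\theta$.}

Over $\{|z|\le3\delta\}$ we pass to the quotient by $\Gamma$, with coordinates $Z=z/\eps$ and $\chi=(\chi_1,\chi_2)\in\TT$. The metric $g_\eps:=\eps^{-2}g$ takes the form
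\begin{equation}\label{eq:metric}
g_\eps=\Phi(z)^{-2}\hat g_{ab}(z)\,dZ^adZ^b+G_{ab}(z)\,d\chi_ad\chi_b .
\end{equation}
The coefficients have uniformly bounded derivatives in $z$, and
\begin{equation}\label{eq:metric2}
\hat g=I+O(|z|^2),\qquad G=I+O(\eps+|z|),\qquad \sqrt{\det G}=c_\eps\Phi,
\end{equation}
where $c_\eps$ is a constant that tends to $1$.

\subsection{The initial hypersurfaces}

The construction has $2N$ parameters,
\[
\xi=(p,\mu_1,\dots,\mu_{N-1},\sigma_1,\dots,\sigma_{N-1})\in\R^2\times(0,\infty)^{N-1}\times\R^{N-1}.
\]
They range over a closed ball $\mathcal D$ that is independent of $k$ and is chosen in Proposition~\ref{prop:balance}. All estimates are uniform for $\xi\in\mathcal D$ and large $k$. Define lengths $L_j=\ell+O(1)$ and points $P_j$ of the $Z$-plane by
\[
e^{-2L_j}=\eps\mu_j,\qquad P_1=\ell p,\qquad P_{j+1}+b_{-\be_1}=P_j+b_{\be_1}+L_j(\be_1+\sqrt\eps\,\sigma_j\be_2).
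\]
Thus
\begin{equation}\label{eq:positions}
P_j=\ell\,(p+(j-1)\be_1)+O(1).
\end{equation}
Write $\chi_{[j]}=\chi_1$ for odd $j$ and $\chi_{[j]}=\chi_2$ for even $j$. Let $R_1=R_0+2$, and fix a cutoff function $\eta$ with $\eta(s)=0$ for $s\le R_0+1$ and $\eta(s)=1$ for $s\ge R_1$. The hypersurface $\Sigma^0=\Sigma^0_{k,\xi}\subset W$ is made of the following pieces.

\smallskip
\emph{Cores.} For $1\le j\le N$, the $j$-th core is the set where $(Z-P_j,\chi_{[j]})$ belongs to the core of $\cT$.

\smallskip
\emph{Bridges.} For $1\le j<N$, write $Z=P_j+b_{\be_1}+s\be_1+u\be_2$ and $t=L_j-s$. The $j$-th bridge is the graph, over $\{s\ge R_0,\ t\ge R_0\}$, of
\[
u^0=\eta(t)\,u_{\be_1}(s,\chi_{[j]})+\eta(s)\,u_{-\be_1}(t,\chi_{[j+1]})+\sqrt\eps\,\sigma_j\big(\eta(s)s+(1-\eta(t))t\big).
\]
It joins the $j$-th core smoothly to the next one.

\smallskip
\emph{Free wings.} There remain $2N+2$ pairs $(j,T)$, namely $(j,\pm\bt)$, $(1,-\be_1)$ and $(N,\be_1)$. For each of them, take the leg that starts at $z_0=\eps(P_j+b_T)$ and is close to the leg of direction $T$ at $o$. Write $Z=P_j+b_T+sT+un_T$. For $0\le s\le\delta/\eps$, this leg is the graph of $\bar u(s)=\eps^{-1}\bar U(\eps s)$, where $\bar U(0)=0$. Since $\bar U$ depends smoothly on $z_0$ and vanishes when $z_0=0$, all its derivatives are $O(\eps\ell)$. By \eqref{eq:tangent},
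\begin{equation}\label{eq:slope}
\bar u'(s)=\eps\kappa_T\lan P_j,n_T\ran+O(\eps)\qquad\text{for }s\le\eps^{-1/2}.
\end{equation}
The free wing is the graph, over $R_0\le s\le\delta/\eps$, of
\[
u^0=\eta(s)\,\bar u(s)+\big(1-\eta(s-\ell^2)\big)\,u_T(s,\chi_{[j]}).
\]
Beyond it, $\Sigma^0$ continues as the rest of the leg, which we call an \emph{outer piece}.

\subsection{The topology}

\begin{proposition}[Cancellation]\label{prop:topology}
The manifold $\Sigma^0$ is diffeomorphic to the union of the second leg of $\cS$ with a solid torus, of type $1$ if $N$ is even and of type $2$ if $N$ is odd.
\end{proposition}

\begin{proof}
Here we work in $W$, not in the quotient. Every cross-section $\{s=\text{const}\}$ of a bridge or a wing is a torus parametrized by $\theta$. Let $M_0$ be the solid torus attached to the first core in the direction $-\be_1$. Let $M_j$ be the union of $M_{j-1}$, the $j$-th core, the two solid tori attached to it in the directions $\pm\bt$, and the next bridge if there is one. Since $M_0$ has type $1$, it suffices to show that $M_j$ is a solid torus of the opposite type to $M_{j-1}$. We may assume that $j$ is odd and that $M_{j-1}$ has type $1$, because the other case is obtained by exchanging the indices $1$ and $2$.

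The map $\theta\mapsto(\chi_1,\theta_1)$ is an automorphism of $\TT$. Hence the $j$-th core is the product of a sphere with four holes and the circle of the variable $\theta_1$. Two of its boundary tori are filled with solid tori of type $1$: one is $M_{j-1}$, and the other lies in one of the directions $\pm\bt$. Their meridians $\theta_1=\text{const}$ are boundary circles of the four-holed sphere. After these two fillings we therefore have the product of an annulus and a circle.

The two boundary circles of the annulus lie on adjacent wings of $\cT$. The two sides of $\cT$ occupy alternate sectors between the wings, so $\partial_\chi$ agrees with the boundary orientation on exactly one of two adjacent wings. Hence the two circles, both oriented by $\chi_1$, are homotopic in the annulus. The product structure thus identifies its two boundary tori, up to isotopy, by the identity in the coordinates $(\chi_1,\theta_1)$, and so by the identity in $\theta$. One of these tori is filled with a solid torus of type $2$. Therefore $M_j$ is a solid torus of type $2$.
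\end{proof}

\section{Solving the equation modulo translations}\label{sec:solve}

In this section we perturb $\Sigma^0$ to a hypersurface that is minimal outside the cores, and whose mean curvature on each core lies in a fixed two-dimensional space.

\subsection{The operator and the norms}

Fix a vector field $\bv$ along $\cT$, invariant under $\chi\mapsto-\chi$, with $\lan\bv,\nu\ran\ge\frac12$. We require that $\bv=\nu$ on a nonempty open subset $\mathcal O$ of the core and that $\bv=\pm n_T$ on the wings. We use this field on the cores of $\Sigma^0$, and the constant fields $\pm n_T$ on the bridges and free wings. The signs can be made to agree, because the pieces are joined along a tree.

Near each of the four legs at $o$, fix a transverse bi-rotational vector field that equals $n_T$ in the coordinates $z$ for $|z|\le2\delta$, and $\pm\partial_\psi$ on the end $\{\rho\ge R\}$, if there is one. Multiplied by $\pm\eps$, it extends $\bv$ to the outer pieces. Given a function $\phi$ on $\Sigma^0$, let $\Sigma(\phi)$ be obtained by moving each point $x$ along $\bv$ for the time $\phi(x)$, in a straight line on the cores.

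Define $\cH(\phi)$ by writing the mean curvature vector of $\Sigma(\phi)$ in the metric $g_\eps$ as $\mathbf H=\cH(\phi)\bv^\perp$. If there is an end, we multiply $\cH$ by a fixed positive function that equals $1$ near $o$ and $e^{-\rho^2/6}$ for $\rho\ge R$. On the end we then have
\[
\cH(\phi)=\pm\eps\,\mathcal E(v_0\pm\eps\phi),
\]
where $v_0$ is a trumpet. On a bridge or a free wing, $\Sigma(\phi)$ is the graph of $u=u^0\pm\phi$, and \eqref{eq:metric} gives
\begin{equation}\label{eq:graph}
\begin{gathered}
\pm\cH=a^{ij}(z,\nabla u)\,u_{ij}+\eps\,b(z,\nabla u),\\
a^{ij}=\delta_{ij}-\frac{u_iu_j}{1+|\nabla u|^2}+O(\eps+|z|).
\end{gathered}
\end{equation}
The indices refer to $(s,\chi_1,\chi_2)$, and the functions $a^{ij}$ and $b$ have uniformly bounded derivatives.

We define a scale function $d$ on $\Sigma^0$. It equals $R_0$ on the cores, $\min(s,t)$ on the bridges, $s$ on the free wings and $\delta/\eps$ on the outer pieces. For $x\in\Sigma^0\subset W$, let $B_x$ be the intrinsic ball of a small fixed radius in the metric $d(x)^{-2}g_\eps$. On $B_x$, this metric, the hypersurface and the field $d(x)\bv$ have uniformly bounded geometry, because the tails \eqref{eq:tail} decay faster than any power of $d$. Using this metric on each ball, we set
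\[
\begin{aligned}
\|\phi\|_\cX&=\sup_x\|\phi\|_{C^{2,\alpha}(B_x)}+\|\phi\|_{\cX_\infty},\\
\|f\|_\cY&=\sup_x\frac{\|f\|_{C^{0,\alpha}(B_x)}}{d(x)^{-3}+\eps^2}+\eps^{-2}\|f\|_{\cY_\infty}.
\end{aligned}
\]
If there is an end, the suprema are taken over $\{\rho\le20R\}$. Otherwise the last terms are omitted. Note that $|\nabla\phi|\le Cd^{-1}\|\phi\|_\cX$ on the bridges and free wings.

\begin{lemma}[Error and quadratic terms]\label{lem:error}
We have $\|\cH(0)\|_\cY\le C\sqrt\eps$. Moreover, the second derivative of $\cH:\cX\to\cY$ is uniformly bounded on a ball of fixed radius about $0$.
\end{lemma}

\begin{proof}
The function $\cH(0)$ vanishes where $d\ge2\ell^2$. Where $d\le2\ell^2$, the metric $g_\eps$ differs from the flat one by $O(\eps\ell^2)$, with all derivatives at unit scale. There, on a free wing, the derivatives of $u^0-u_T$ are $O(\eps\ell)$. These errors contribute $O(\eps\ell^{10})$ to the norm.

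It remains to estimate the flat mean curvature of a bridge. Where $d\le R_1$, the bridge differs from a wing of a tower by $O(\sqrt\eps)$, since $e^{-L_j}=O(\sqrt\eps)$. Elsewhere $u^0$ is the sum of three exact solutions, whose derivatives are $O(e^{-s})$, $O(e^{-t})$ and $O(\sqrt\eps)$, and the third of which is linear. The nonlinear part of the flat equation is at least cubic and contains a second derivative. So the error is $O(\sqrt\eps\,e^{-d})$, with its derivatives, and this proves the first claim.

In the metric $d^{-2}g_\eps$ on $B_x$, the displacement is $\phi/d$ and the mean curvature is a bounded multiple of $d\,\cH$. By the bounded geometry, $d\,\cH$ is a smooth function of $\phi/d$ with uniform bounds. Hence the second derivative of $\cH$ is $O(d^{-3})$ on $B_x$. On the end it is $O(\eps^3)$, as a map into $\cY_\infty$.
\end{proof}

\subsection{The linear problem}

Fix a smooth function $\varpi\ge0$ on $\cT$ that is even in $\chi$, supported in $\mathcal O$ and not identically zero. For $a=1,2$, let $K_{j,a}$ be the function $\varpi\nu_a$ on the $j$-th core, extended by zero. For $c=(c_{j,a})\in\R^{2N}$ we write $c\cdot K=\sum c_{j,a}K_{j,a}$. Let $\cL=D\cH(0)$.

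\begin{proposition}[Uniform invertibility]\label{prop:linear}
For large $k$ and every $f\in\cY$, there is a unique pair $(\phi,c)\in\cX\times\R^{2N}$ such that
\[
\cL\phi=f+c\cdot K,\qquad \int\phi\,K_{j,a}=0\quad\text{for all }j,a,
\]
where the integrals use the flat area element of the cores. It satisfies $\|\phi\|_\cX+|c|\le C\|f\|_\cY$.
\end{proposition}

\begin{proof}
The problem has index zero, by Lemma~\ref{lem:end} in the noncompact case, so it suffices to prove the estimate. The Schauder estimates on the balls $B_x$, together with Lemma~\ref{lem:end}(ii), give
\[
\|\phi\|_\cX\le C\big(\sup|\phi|+|c|+\|f\|_\cY\big).
\]
If the estimate fails, there are therefore solutions with $k\to\infty$, $\|f\|_\cY\to0$ and $\sup|\phi|+|c|=1$, and these satisfy $\|\phi\|_\cX\le C$. We pass to subsequences freely.

\smallskip
\emph{Step 1: the towers.} Near the $j$-th core, $\Sigma^0$ converges smoothly to $\cT\times\R/2\pi\Z$. The normal component $\lan\bv,\nu\ran\phi$ converges to a bounded function $\phi_\infty$, whose gradient tends to $0$ along the wings and which satisfies
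\[
(\Delta+|A|^2)\phi_\infty=\varpi\,(c_{j,1}\nu_1+c_{j,2}\nu_2),
\]
where $c$ now denotes its limit. Multiply by the Jacobi field $c_{j,1}\nu_1+c_{j,2}\nu_2$ and integrate by parts. The boundary terms tend to zero, so $c_{j,1}=c_{j,2}=0$. By Lemma~\ref{lem:scherk}, $\phi_\infty$ is a combination of $\nu_1,\nu_2,\nu_3$. It is even in $\chi$, whereas $\nu_3$ is odd, and it is orthogonal to $\varpi\nu_1$ and $\varpi\nu_2$. So $\phi_\infty=0$. Thus $c\to0$, and $\phi\to0$ uniformly on $\{d\le D\}$ for every fixed $D$.

\smallskip
\emph{Step 2: the bridges and the free wings.} There $|\nabla^2u^0|\le C(e^{-d}+\eps)$. Linearizing \eqref{eq:graph}, we obtain
\[
|\cL\phi-a^{ij}\phi_{ij}|\le C(e^{-d}+\eps)(|\nabla\phi|+\eps|\phi|).
\]
Since $|\nabla\phi|\le C/d$ and $\eps d\le\delta$, it follows that
\[
|a^{ij}\phi_{ij}|\le C\big(d^{-3}+\eps^{1/2}d^{-3/2}\big).
\]
On a bridge, the first term on the right dominates the second. We apply the maximum principle for $a^{ij}\partial_i\partial_j$ on $\{d\ge D\}$. As barriers we use multiples of $2/D-1/s-1/t$ on a bridge, and of $1/D-1/s+\sqrt{\eps s}$ on a free wing. The latter is at least $\sqrt\delta$ on the outer boundary, where $|\phi|\le1$. In both cases we get
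\begin{equation}\label{eq:barrier}
|\phi|\le\sup_{\{d=D\}}|\phi|+\frac CD+C\sqrt{\eps d}.
\end{equation}

\smallskip
\emph{Step 3: the legs.} In the metric $g$, each free wing with its outer piece converges to one of the four legs at $o$, smoothly away from the boundary. The function $\phi$ converges locally to a bounded solution of the linearized equation on that leg. The limit is invariant under $\TT$, because $\Gamma$ becomes dense. By Step~1 and \eqref{eq:barrier}, it tends to $0$ at $o$. As the leg is regular, the limit is zero.

Steps 1 to 3, with Lemma~\ref{lem:end}(i) on the end, give $\sup|\phi|+|c|\to0$. This is a contradiction.
\end{proof}

\subsection{The nonlinear problem}

\begin{proposition}[Reduction to finite dimensions]\label{prop:nonlinear}
For large $k$ and every $\xi\in\mathcal D$, there are $\phi\in\cX$ and $c(\xi)\in\R^{2N}$, depending continuously on $\xi$, such that
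\[
\cH(\phi)=c(\xi)\cdot K,\qquad \|\phi\|_\cX\le C\sqrt\eps .
\]
The hypersurface $\Sigma_\xi:=\Sigma(\phi)$ is properly embedded.
\end{proposition}

\begin{proof}
Write $\cH(\phi)=\cH(0)+\cL\phi+Q(\phi)$, and let $\mathcal G:f\mapsto\phi$ be the operator of Proposition~\ref{prop:linear}. By Lemma~\ref{lem:error}, the map $\phi\mapsto-\mathcal G(\cH(0)+Q(\phi))$ is a contraction of a ball of radius $C\sqrt\eps$ in $\cX$. For fixed $k$, the hypersurfaces $\Sigma^0$ can be parametrized by a fixed manifold, smoothly in $\xi$ and as graphs on the end. So the fixed point and $c$ are continuous in $\xi$.

Within a small multiple of $\ell$ from $P_j$, the hypersurface $\Sigma_\xi$ is a small graph over an embedded tower. The cores are at distance comparable to $\ell$ from each other, and free wings of different directions diverge linearly. Legs close to different legs at $o$ stay at a fixed $g$-distance from each other outside $\{|z|\le\delta/2\}$.

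It remains to compare the $N$ legs that are close to one leg of $\cB$. They are graphs, over a slight extension of that leg, of
\[
\lan z_0,\bn\ran J/J(o)+O(\eps^2\ell^2).
\]
Since $J$ has no zeros, \eqref{eq:positions} shows that they are at $g$-distance at least $C^{-1}\eps\ell$ from each other. The function $\phi$ and the tails move their points by $O(\eps)$ in the metric $g$, so they remain disjoint. Finally, the end is a graph over the cone, hence proper.
\end{proof}

\section{The forces}\label{sec:forces}

It remains to choose $\xi$ so that $c(\xi)=0$. We read $c$ from the first variation of $\Sigma_\xi$ along the coordinate fields $\partial_a=\partial/\partial Z^a$, working in the quotient by $\Gamma$.

\subsection{The flux formula}

The \emph{flux} through a cross-section $\{s=\text{const}\}$ of a bridge or a free wing of $\Sigma_\xi$ is the vector of $\R^2$ with components
\[
\frac1{4\pi^2c_\eps}\int g_\eps(\partial_a,\nu_\partial),
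\]
where $\nu_\partial$ is the unit conormal pointing toward increasing $s$. Let $\Omega_j$ be the part of $\Sigma_\xi$ around the $j$-th core that is cut off by the middle sections of the bridges and by the sections $s=\eps^{-1/2}$ of the free wings. Define $F_j\in\R^2$ by
\[
(F_j)_a=\frac1{4\pi^2c_\eps}\int_{\Omega_j}g_\eps(\mathbf H,\partial_a).
\]
Since $\mathbf H=(c\cdot K)\bv^\perp$, the vector $F_j$ is the image of $(c_{j,1},c_{j,2})$ under a matrix that converges to a positive multiple of $(\int\varpi\nu_a\nu_b)_{a,b}$. Therefore
\begin{equation}\label{eq:criterion}
c(\xi)=0\quad\Longleftrightarrow\quad F_1=\dots=F_N=0 .
\end{equation}
We write $\avg$ for the average over $\chi\in\TT$.

\begin{lemma}[Forces and fluxes]\label{lem:flux}
\leavevmode
\begin{enumerate}
\item[(i)] The vector $F_j$ is the sum of the outward fluxes through the four components of $\partial\Omega_j$, up to an error $O(\eps)$.
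\item[(ii)] Suppose that $|z|\le C\eps^{1/2}$ and $|\nabla u|\le C\eps^{1/4}$ on a cross-section of a graph $u$ of direction $T$. Then its flux is
\[
\Big(1+\tfrac12\avg\big(|\nabla_\chi u|^2-u_s^2\big)\Big)T+\Big(\avg u_s+O(\sup|\nabla u|^3)\Big)n_T+O(\eps).
\]
\item[(iii)] The flux through the section $s=\eps^{-1/2}$ of the free wing $(j,T)$ is
\[
T+\eps\kappa_T\lan P_j,n_T\ran n_T+O(\eps).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By the first variation formula, the error is a bounded multiple of the integral over $\Omega_j$ of
\[
\dive_{\Sigma_\xi}\partial_a=\partial_a\log\sqrt{\det g_\eps}-\tfrac12(\partial_ag_\eps)(\nu,\nu).
\]
Let $\nu^\chi$ be the component of the unit normal that is tangent to the torus. By \eqref{eq:metric} and \eqref{eq:metric2},
\[
\begin{aligned}
\partial_a\log\sqrt{\det g_\eps}&=-\partial_a\log\Phi+O(\eps^2|Z|),\\
\tfrac12(\partial_ag_\eps)(\nu,\nu)&=-\partial_a\log\Phi+O(\eps^2|Z|+\eps|\nu^\chi|^2).
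\end{aligned}
\]
The leading terms cancel. On $\Omega_j$ we have $|Z|\le C\eps^{-1/2}$ and $|\nu^\chi|\le C(e^{-d}+\sqrt\eps/d)$, so the integral is $O(\eps)$.

(ii) By \eqref{eq:metric} and \eqref{eq:metric2}, the area element of the graph is $c_\eps\mathcal A\,ds\,d\chi$, where
\[
\mathcal A=\big(1+u_s^2+\Phi^{-2}G^{ab}u_{\chi_a}u_{\chi_b}\big)^{1/2}+O(|z|^2),
\]
and the expansion may be differentiated with respect to $\nabla u$. The components of the flux along $T$ and $n_T$ are the averages of $\mathcal A-u_s\,\partial\mathcal A/\partial u_s$ and of $\partial\mathcal A/\partial u_s$. Expanding them gives (ii).

(iii) On this section $u=\bar u\pm\phi$, and $|\nabla\phi|\le C\sqrt\eps/d=C\eps$. The claim follows from (ii) and \eqref{eq:slope}.
\end{proof}

\subsection{The attraction between crossed towers}

A flat bridge has flux $\be_1$. The next result shows that a bridge between crossed towers pulls slightly harder.

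\begin{proposition}[Attraction]\label{prop:attraction}
The flux through the middle section of the $j$-th bridge is
\[
\Big(1+\tfrac34a_0^4\,\mu_j\,\eps\ell+O(\eps)\Big)\be_1+\sqrt\eps\,\big(\sigma_j+O(1/\ell)\big)\be_2 .
\]
\end{proposition}

\begin{proof}
Write $L=L_j$ and $t=L-s$, so that $e^{-L}$ is comparable to $\sqrt\eps$. We may assume that $j$ is odd. For $R_1\le s\le L-R_1$, the bridge is the graph of
\[
u=u^++u^-+\sqrt\eps\,\sigma_js\pm\phi,
\]
where $u^+=u_{\be_1}(s,\chi_1)$ and $u^-=u_{-\be_1}(t,\chi_2)$. By \eqref{eq:tail}, their leading terms are
\[
A=a_+e^{-s}\cos\chi_1\quad\text{and}\quad B=a_-e^{-t}\cos\chi_2,\qquad |a_\pm|=a_0 .
\]
The bridge is minimal in $g_\eps$, so \eqref{eq:graph} gives
\begin{equation}\label{eq:bridge}
\Delta u=\mathcal N(u)+O(\eps\ell),\qquad \mathcal N(u):=\frac{u_iu_ju_{ij}}{1+|\nabla u|^2},
\end{equation}
with the flat Laplacian. At $s=L/2$ we have $|\nabla u|\le C\eps^{1/4}$, and Lemma~\ref{lem:flux}(ii) applies.

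\smallskip
\emph{Step 1: the transverse component.} Since $\Delta u^+=\mathcal N(u^+)=O(e^{-3s})$ and $u^+$ decays, $\avg u^+_s=O(e^{-3s})$. The same holds for $u^-$, with $t$ in place of $s$. At the middle section $|\nabla\phi|\le C\sqrt\eps/\ell$. Hence $\avg u_s=\sqrt\eps\,(\sigma_j+O(1/\ell))$ there, which gives the component along $\be_2$.

\smallskip
\emph{Step 2: reduction to two modes.} Let $\beta_i(s)=2\avg(u\cos\chi_i)$ for $i=1,2$. At $s=L/2$, the function $u-\beta_1\cos\chi_1-\beta_2\cos\chi_2$ has gradient $O(\sqrt\eps)$. By the orthogonality of Fourier modes, the component of the flux along $\be_1$ is
\begin{equation}\label{eq:twomodes}
1+\tfrac14\big(\beta_1^2-\beta_1'^2\big)+\tfrac14\big(\beta_2^2-\beta_2'^2\big)+O(\eps),
\end{equation}
evaluated at $s=L/2$.

\smallskip
\emph{Step 3: the resonant term.} Let $L/2\le s\le L-R_1$. In this range $\sqrt\eps\le Ce^{-s}\le Ce^{-t}$, and the first and second derivatives of $u-u^--A$ are $O(\sqrt\eps)$. Expanding $\mathcal N$ about $u^-$, we obtain
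\[
\mathcal N(u)=\mathcal N(u^-)+2A_iB_jB_{ij}+B_iB_jA_{ij}+O\big(e^{-3t-s}+\sqrt\eps\,e^{-2t}+e^{-t-2s}\big),
\]
where repeated indices are summed over $(s,\chi_1,\chi_2)$. The function $\mathcal N(u^-)$ does not depend on $\chi_1$. Since $A_s=-A$, $B_s=B$ and $|\nabla B|^2=a_0^2e^{-2t}$, we have
\[
2A_iB_jB_{ij}+B_iB_jA_{ij}=-a_0^2e^{-2t}\,(2-\cos^2\chi_2)\,A .
\]
We take the coefficient of $\cos\chi_1$ in \eqref{eq:bridge} and multiply it by $e^{-s}$. This gives
\[
\big(e^{-s}(\beta_1+\beta_1')\big)'=e^{-s}(\beta_1''-\beta_1)=-\tfrac32a_+a_0^2e^{-2L}+O\big(\eps e^{-t}+\sqrt\eps\,e^{-2s}+\eps\ell e^{-s}\big).
\]
The error term has integral $O(\eps)$ over $[L/2,L-R_1]$. At $s=L-R_1$, both $\beta_1$ and $\beta_1'$ are $O(\sqrt\eps)$, so $e^{-s}(\beta_1+\beta_1')=O(\eps)$ there. Integrating back to $s=L/2$, we find
\[
e^{-s}(\beta_1+\beta_1')=\tfrac34a_+a_0^2\,Le^{-2L}+O(\eps).
\]

\smallskip
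\emph{Step 4: conclusion.} At $s=L/2$ we also have $e^s(\beta_1-\beta_1')=2a_++O(\eps^{1/4})$. Multiplying the last two expansions gives
\[
\beta_1^2-\beta_1'^2=\tfrac32a_0^4\,Le^{-2L}+O(\eps).
\]
Exchanging $s$ and $t$ gives the same formula for $\beta_2$. Since $Le^{-2L}=\mu_j\eps\ell+O(\eps)$, the claim follows from \eqref{eq:twomodes}.
\end{proof}

\subsection{Balancing}

\begin{proposition}[Equilibrium]\label{prop:balance}
The ball $\mathcal D$ can be chosen so that, for every large $k$, there is $\xi\in\mathcal D$ with $c(\xi)=0$.
\end{proposition}

\begin{proof}
Let $S_j=F_1+\dots+F_j$, and put $x_i=\lan p+(i-1)\be_1,\bn\ran$. In $S_j$, the fluxes through the first $j-1$ bridges cancel exactly. By Lemma~\ref{lem:flux}(iii) and \eqref{eq:positions}, the free wings $(i,\pm\bt)$ together contribute $\eps\ell\,\kappa_\cB x_i\bn+O(\eps)$. Lemma~\ref{lem:flux} and Proposition~\ref{prop:attraction} therefore give, for $j<N$,
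\[
\begin{aligned}
\frac{S_N}{\eps\ell}&=\kappa_\cB\sum_{i=1}^Nx_i\,\bn+\kappa_\cS\lan p,\be_2\ran\be_2+O(1/\ell),\\
\frac{\lan S_j,\be_1\ran}{\eps\ell}&=\tfrac34a_0^4\,\mu_j+\kappa_\cB n_1\sum_{i=1}^jx_i+O(1/\ell),\\
\frac{\lan S_j,\be_2\ran}{\sqrt\eps}&=\sigma_j+O(1/\ell).
\end{aligned}
\]
The leading terms define an affine map of $\R^{2N}$ that does not depend on $k$. It is invertible, because $\bn$ and $\be_2$ are linearly independent and $\kappa_\cB\kappa_\cS\ne0$. Its zero is
\[
p=-\frac{N-1}2\,\be_1,\qquad \mu_j=\frac{2\kappa_\cB n_1^2}{3a_0^4}\,j(N-j),\qquad \sigma_j=0 .
\]
Since $\kappa_\cB>0$, all the $\mu_j$ are positive, and we take for $\mathcal D$ a small closed ball centered at this point. The left-hand sides are continuous on $\mathcal D$ and converge uniformly to the affine map as $k\to\infty$. By Brouwer's degree they have a common zero for large $k$, and \eqref{eq:criterion} completes the proof.
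\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We first collect the properties of the hypersurfaces just constructed. The following statement contains Theorem~\ref{thmD}.

\begin{theorem}[Gluing]\label{thm:gluing}
Let $(\cB,\cS)$ be an admissible pair and let $N\ge1$. For every large $k$ there is a smooth, properly embedded minimal hypersurface $\Sigma_k\subset(W,g)$ such that:
\begin{enumerate}
\item[(i)] $\Sigma_k\to N\cB+\cS$ as varifolds, and the $g$-volumes converge;
\item[(ii)] $\Sigma_k$ is diffeomorphic to the union of the second leg of $\cS$ with a solid torus, of type $1$ if $N$ is even and of type $2$ if $N$ is odd;
\item[(iii)] if $\cS$ ends in a trumpet, then $\Sigma_k$ is smoothly asymptotic to a cone with smooth link;
\item[(iv)] if $N\ge2$, only finitely many orthogonal transformations preserve $\Sigma_k$.
\end{enumerate}
\end{theorem}

\begin{proof}
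Let $\Sigma_k=\Sigma_\xi$, with $\xi$ as in Proposition~\ref{prop:balance}. It is minimal and of class $C^{2,\alpha}$, hence smooth, and it is properly embedded by Proposition~\ref{prop:nonlinear}. Item (ii) is Proposition~\ref{prop:topology}.

(i) For any small $\delta'>0$, the $2N+2$ sheets of $\Sigma_k$ outside $\{|z|\le\delta'\}$ converge to the corresponding legs, in $C^2$ on compact sets and in $\cX_\infty$ on the end. For large $k$, the part inside has $g$-volume at most $C(kk'-1)\eps^3\cdot\delta'/\eps\le C\delta'$.

(iii) The end is the graph of a solution $v\in\cX_\infty$ of $\mathcal E(v)=0$. By \eqref{eq:parabolic}, $\tilde v$ is a solution of the mean curvature flow with bounded parabolic $C^{2,\alpha}$ norm. By interior estimates, it converges smoothly as $t\to0$ to a function of $\theta$ alone.

(iv) Otherwise, along a subsequence, there are rotation fields $Y_k$ of unit norm that are tangent to $\Sigma_k$ and converge to a rotation field $Y\ne0$. By (i), $Y$ preserves $\cB\cup\cS$, and so it is tangent to the flat torus $\cB\cap\cS$. It follows that $Y=y_1\partial_{\theta_1}+y_2\partial_{\theta_2}$ for constants $y_1,y_2$. Near the cores, in the coordinates $(Z,\chi)$, the fields $\eps Y_k$ converge to
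\[
y_1h_1(o)\,\partial_{\chi_1}+y_2h_2(o)\,\partial_{\chi_2}.
\]
This field is tangent to the limit of the first tower, so $y_1=0$. It is also tangent to the limit of the second, so $y_2=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Apply Theorem~\ref{thm:gluing} to the pairs $(\s^3(r_0),\cS_i)$ of Proposition~\ref{prop:gaussian}. The second leg of $\cS_i$ is diffeomorphic to $\TT\times[0,\infty)$, so each of the resulting self-shrinkers is diffeomorphic to $\s^1\times\R^2$. It is asymptotically conical, so its entropy is its Gaussian area, which is $(4\pi)^{-3/2}$ times its $g$-volume. Choosing $k=k(i)$ large enough gives the required sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Apply Theorem~\ref{thm:gluing} to the pair of Proposition~\ref{prop:clifford}. The second leg of $\mathcal C'$ is a solid torus of type $1$. Its union with a solid torus of type $2$ is $\s^3$, and its union with one of type $1$ is $\s^1\times\s^2$.
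\end{proof}

\begin{proof}[Proof of Corollary~\ref{thmC}]
For $n=2$, the only self-shrinkers in (i) are the round cylinders \cite{Brendle}. For $n\ge3$, take the products of the self-shrinkers of Theorem~\ref{thmA} with $\R^{n-3}$, which have the same entropy. For (ii), take the cones over the spheres $\Sigma_i$ of Theorem~\ref{thmB}, whose densities are $|\Sigma_i|/2\pi^2$.
\end{proof}

\end{document}
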